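\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Polyhedral singular sets]{Singular sets of Monge-Amp\`{e}re metrics with split monodromy are polyhedral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a regularity theorem for the singular sets of the Monge-Amp\`{e}re metrics predicted by mirror symmetry. Suppose that a noncollapsed $n$-dimensional space with nonnegative Ricci curvature carries an integral Monge-Amp\`{e}re metric away from an arbitrary closed set of dimension less than $n-1$, and that the local monodromy has the block form found in toric degenerations. Then the non-removable singularities form, locally, a finite balanced polyhedral complex of codimension two with positive weights. In dimension three they form a graph. The main step is a pointwise divergence inequality which determines the sign of the monodromy.
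\end{abstract}
\maketitle

\section{Introduction}
A Monge-Amp\`{e}re metric is a Riemannian metric which, in an atlas with affine transition maps, is locally the Hessian of a convex solution to
\begin{equation}\label{MA}
\det D^2u = 1.
\end{equation}
It is called integral if the linear parts of the transition maps lie in $GL(n,\Z)$. Gross and Wilson \cite{GW} and Kontsevich and Soibelman \cite{KS} conjectured that maximally degenerating Calabi-Yau manifolds collapse to a space that carries such a metric away from a set of codimension two. When $n = 3$ this set is expected to be a graph, which has motivated the construction of examples with Y-shaped and polyhedral singularities (\cite{LYZ}, \cite{M2}, \cite{MR}, \cite{L1}, \cite{HJMM}).

In these constructions, as in the theories of \cite{Gr}, \cite{GS} and \cite{Z}, the shape of the singular set is prescribed in advance or dictated by symmetry. What is known in general concerns only its size. For general degenerations, Li \cite{L2} obtains a smooth solution to (\ref{MA}) on an open set of full measure. For Alexandrov solutions to (\ref{MA}) the singular set has vanishing $\mathcal{H}^{n-1}$ measure, but it can be a fractal of dimension $n-1$ (\cite{M1}). The conjecture in \cite{KS} itself asks only for a bound on the Hausdorff dimension. Finer results are available when $n = 2$ (\cite{CH}, \cite{SZ}).

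In this paper we show that, for the type of monodromy considered by Gross and Siebert, the polyhedral shape is forced by the equation. We work in the following class.

\begin{defn}\label{Def}
A singular Monge-Amp\`{e}re manifold of dimension $n \geq 2$ is a pair $(X,\Sigma)$, where $(X,d,\mathcal{H}^n)$ is an $\mathrm{RCD}(0,n)$ space, $\Sigma \subset X$ is closed with Hausdorff dimension less than $n-1$, and $M := X \backslash \Sigma$ is locally isometric to a smooth manifold with an integral Monge-Amp\`{e}re metric $g$. We denote by $\Gamma \subset \Sigma$ the set of points across which the affine structure and the metric do not extend smoothly.
\end{defn}

\noindent The $\mathrm{RCD}(0,n)$ condition is the weak form of $\Ric \geq 0$ that passes to limits. We say that the monodromy is \emph{split} at $p \in X$ if the charts $x = (x',x'') \in \R^k \times \R^l$ of $M$ near $p$, with $k,\,l \geq 1$, can be chosen so that all transition maps have linear part
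\begin{equation}\label{Split}
(x',\,x'') \mapsto (x',\, x'' + Nx'), \quad N \text{ an integer matrix}.
\end{equation}
Equivalently, $(A-I)(B-I) = 0$ for all $A,\,B$ in the local linear monodromy group. This holds at every point of the affine manifolds attached to toric degenerations (\cite{GS}, Section 1). In this case $y := x'$ and $z := D_{x''}u$ are local coordinates on $M$, defined up to additive constants. Our main result is:

\begin{thm}\label{Main}
Let $(X,\Sigma)$ be a singular Monge-Amp\`{e}re manifold whose monodromy is split at $p$. Then the tangent cone to $X$ at $p$ is $\R^n$, and $(y,z)$ defines a homeomorphism from a neighborhood of $p$ onto a ball centered at $(y,z)(p) = 0$. In this ball $\Gamma$ is either empty or a finite union of cones
$$E_1 \times E_2, \qquad E_1 \subset \mu^{\perp} \subset \R^k, \quad E_2 \subset \nu^{\perp} \subset \R^l,$$
where $E_1$ and $E_2$ are rational polyhedral cones of codimension one with primitive integer normals $\mu$ and $\nu$. The linear monodromy around $E_1 \times E_2$ is
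$$x'' \mapsto x'' - w\,(\mu \cdot x')\,\nu$$
for a positive integer $w$, and these weights are balanced.
\end{thm}

\noindent Loops are oriented counterclockwise in the coordinates $(\mu \cdot y,\, \nu \cdot z)$. Balanced means that the matrices $w\,\mu \otimes \nu$, with coherent orientations, sum to zero around each face of dimension $n-3$. Thus $\Gamma$ is a tropical variety with focus-focus monodromy of the sign required in \cite{GS}. No regularity is assumed of $\Sigma$, and $X$ is not assumed to be a topological manifold. When $n = 3$, $X$ is compact and the monodromy is split everywhere, it follows that $\Gamma$ is a finite graph whose vertices are described by lattice polygons (Theorem \ref{YShaped}).

\begin{rem}
The limit spaces in Conjecture 1 of \cite{KS} satisfy Definition \ref{Def}, provided the limit measure is a multiple of the Riemannian volume of $M$. Indeed, they are $\mathrm{RCD}(0,2n)$ and the Laplacian is the trace of the Hessian almost everywhere, so they are $\mathrm{RCD}(0,n)$ by the Bochner inequality (\cite{G2}, \cite{EKS}). We do not prove that conjecture. Rather, we show that its dimension bound improves to a polyhedral structure wherever the monodromy is split. Other monodromy groups, including non-abelian unipotent ones, are not covered by our argument.
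\end{rem}

\begin{rem}
Singularities with trivial monodromy are removable by Theorem \ref{Main}, so those in \cite{M1}, \cite{M2} and \cite{MR} cannot occur in this setting. The curvature condition is needed, as one sees from covers of flat $\R^3$ branched along an arbitrary curve. For the role of integrality see Remark \ref{Painleve}.
\end{rem}

The proof has three steps. We first use Calabi's formula for the Ricci curvature and methods of Cheeger and Colding to show that $(y,z)$ is a chart across $\Sigma$. In this chart (\ref{MA}) becomes the split Monge-Amp\`{e}re equation of Zharkov \cite{Z}, and the monodromy is recorded by a distribution $T$ supported in $\Sigma$. In \cite{Z} this distribution is a prescribed polyhedral source term. The second and main step is to prove that $T \geq 0$ without knowing anything about its support. Finally, positivity and integrality produce monotone maps with values in a lattice, and these can only jump along finitely many hyperplanes.

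Section \ref{Prelim} contains some identities and the results we need about $\mathrm{RCD}$ spaces. The three steps are carried out in Sections \ref{Chart}, \ref{Pos} and \ref{ProofMain}. In Section \ref{YSing} we specialize to three dimensions.

\section{Preliminaries}\label{Prelim}

In this section $U \subset X$ is an open set on which the transition maps have the form (\ref{Split}). We write $m = \mathcal{H}^n$. The symbols $\nabla,\, \dv$ and $\Delta$ refer to the metric $g$. Indices range over $1 \leq i,j \leq k$, $\;k < \alpha,\beta \leq n$ and $1 \leq a,b,c,d \leq n$.

\subsection{Split Coordinates}
Let $F = (F_1,\dots,F_n) := (y,z)$. The forms $dF_a$ are globally defined on $U \backslash \Sigma$. As in \cite{Z}, we take the partial Legendre transform $K(y,z) := u - x'' \cdot z$, which satisfies $K_y = D_{x'}u$ and $K_z = -x''$. With $W := K_{yy}$ and $V := -K_{zz}$ we have
\begin{equation}\label{SMA}
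g = W \oplus V, \qquad \det W = \det V =: \rho, \qquad dm = \rho\,dy\,dz.
\end{equation}
A change of chart adds an integer matrix to $\theta := K_{yz}$. Hence $W$, $V$, $D^3K$ and the functions $e^{2\pi \sqrt{-1} K_{ab}}$ are single-valued. Since cofactor matrices are divergence-free, $\Delta = g^{ab}\partial_{ab}$. In particular the $F_a$ are harmonic. We denote their Gram matrix by $G := W^{-1} \oplus V^{-1}$.

To \emph{normalize} at a point means to make real linear changes in $y$ and in $z$ so that $G = I$ there. This preserves (\ref{SMA}). Let $A := D^3K$. Differentiating the equation we get, at a normalized point,
\begin{equation}\label{Diff}
\sum_a A_{aac} = 0, \qquad \Delta K_{ab} = \sum_{i,j} A_{aij}A_{bij} - \sum_{\alpha,\beta} A_{a\alpha\beta}A_{b\alpha\beta}.
\end{equation}
After a shear in $x$ we have $D^2u = I$ and $D^3u = A$ at this point. Thus $\nabla^2F_a = \pm\frac{1}{2}A_{a\,\cdot\,\cdot}$, and Calabi's formula \cite{Ca} reads
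\begin{equation}\label{Calabi}
\Ric(e,e) = \tfrac{1}{4}|A(e,\cdot,\cdot)|^2.
\end{equation}
We give positive definite matrices the invariant metric $|G^{-1/2}\,dG\,G^{-1/2}|$, with distance function $\dist$. In this metric, (\ref{Calabi}) implies that
\begin{equation}\label{Speed}
|\partial_e G| \leq 2\Ric(e,e)^{1/2}.
\end{equation}

\subsection{Superharmonic Quantities}
For a subset $I$ of $\{1,\dots,k\}$ or of $\{k+1,\dots,n\}$ we let
$$G_I := (G_{ab})_{a,b \in I}, \qquad h_I := -\log\det G_I,$$
with $h_{\emptyset} = 0$. Note that $h_{\{1,\dots,k\}} = \log\rho$.

\begin{lem}\label{Super}
Normalize at a point, preserving the span of $\{dF_a\}_{a \in I}$. Then at this point
$$\partial_c h_I = \pm\sum_{a \in I}A_{aac}, \qquad -\Delta h_I = Q_I := \sum_{a \in I,\; b \notin I,\; c}A_{abc}^2 \geq \frac{1}{n}|\nabla h_I|^2,$$
with the plus sign if $I \subset \{1,\dots,k\}$ and the minus sign otherwise.
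\end{lem}
\begin{proof}
By the symmetry $K \to -K$ we may assume that $I \subset \{1,\dots,k\}$. Let $I' = \{1,\dots,k\} \backslash I$. Then $h_I = \log\det W - \log\det W_{I'}$, which gives the gradient. We have
$$\Delta \log\det W_{I'} = \sum_{i \in I'}\Delta K_{ii} - \sum_{i,j \in I',\;c}A_{ijc}^2,$$
and similarly for $W$. Subtracting and using (\ref{Diff}) gives the Laplacian. For the inequality apply Cauchy-Schwarz, writing $\partial_ch_I = -\sum_{b \notin I}A_{bbc}$ when $c \in I$.
\end{proof}

Let $H$ be the sum of the $h_I$ over the sets $\{1,\dots,i\}$ and $\{k+1,\dots,\alpha\}$. After a triangular normalization, every $A_{abc}^2$ with $a \neq b$ appears in $-\Delta H$. The remaining entries are controlled by (\ref{Diff}), so on $U \backslash \Sigma$ we have
\begin{equation}\label{HIneq}
-\Delta H \geq c(n)|A|^2, \qquad |\partial_eH| \leq C(n)\Ric(e,e)^{1/2}.
\end{equation}

\subsection{Results on RCD Spaces}
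We call $m(B_r(x))/(\omega_nr^n)$ the volume ratio of $B_r(x)$, and its limit as $r \to 0$ the density at $x$. We will use the following facts.

\begin{enumerate}
\item[(R1)] Volume ratios are at most one, nonincreasing in $r$, and continuous under pointed Gromov-Hausdorff convergence. The density at $x$ is one if and only if the tangent cone is $\R^n$ (\cite{DG}). The Poincar\'{e} inequality holds (\cite{R}), hence so do the John-Nirenberg inequality and the De Giorgi-Moser estimates (\cite{BB}).

\item[(R2)] We have $\Delta\, d(x,\cdot)^2 \leq 2n$ (\cite{G1}). If $\Delta f$ is constant, then $f$ satisfies interior gradient estimates (\cite{J}), $|\nabla f|^2 \in W^{1,2}_{loc}$, and $\Delta|\nabla f|^2 \geq \frac{2}{n}(\Delta f)^2$ weakly (\cite{ZZ}). Balls admit cutoff functions with scale-invariant bounds on the gradient and Laplacian (\cite{MN}).

\item[(R3)] Since $\mathcal{H}^{n-1}(\Sigma) = 0$, each point of $M$ is joined to almost every other point by a minimizing geodesic that lies in $M$ (\cite{KM}, Appendix A).

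\item[(R4)] A harmonic map $\Phi: B_r(x) \to \R^n$ is called $\delta$-splitting if the averages of $|\nabla\Phi_a \cdot \nabla\Phi_b - \delta_{ab}|$ are at most $\delta$. There is $c(n) > 0$, and for each small $\epsilon > 0$ there is $\delta > 0$, with the following properties. If $B_r(x)$ has volume ratio at least $1-\delta$, then $B_{cr}(x)$ carries an $\epsilon$-splitting map. If $\Phi$ is $\delta$-splitting on $B_r(x)$, then $B_{cr}(x)$ has volume ratio at least $1-\epsilon$, and $\Phi$ maps it homeomorphically onto an open set, changing distances by at most $\epsilon r$ (\cite{BNS}, Section 3, and \cite{HP}, following \cite{CJN}).

\item[(R5)] Away from a set of dimension at most $n-3$ (empty if $n = 2$), every point has a tangent cone that is the product of $\R^{n-2}$ with the cone over a circle of length at most $2\pi$. This follows from the stratification in \cite{DG}. Cones with boundary are excluded by \cite{BNS}, Section 6, because $\mathcal{H}^{n-1}(\Sigma) = 0$.
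\end{enumerate}

If $E$ is compact with dimension less than $n-q$, where $q \geq 1$, then a covering argument gives Lipschitz functions $0 \leq \eta_j \leq 1$ such that
\begin{equation}\label{Cutoff}
\eta_j = 0 \text{ near } E, \qquad \eta_j \to 1 \text{ off } E, \qquad \int |\nabla\eta_j|^q\,dm \to 0.
\end{equation}
Taking $q = 1$ and truncating, we see that the Poincar\'{e} inequality holds for functions that are smooth only on $M$. Such a function is therefore in $W^{1,2}_{loc}$ wherever its gradient is square integrable. Finally, if $v \in W^{1,2}_{loc}$ is subharmonic and is smooth on $M$, then
\begin{equation}\label{ACPart}
-\int \nabla v \cdot \nabla\psi\,dm \geq \int_M \psi\,\Delta v\,dm
\end{equation}
for all compactly supported $0 \leq \psi \in W^{1,2}$. To see this, write $\psi = \eta\psi + (1-\eta)\psi$ and let $\eta \in C^{\infty}_0(M)$ increase to one.

\section{Coordinates Near the Singular Set}\label{Chart}

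In this section we prove:

\begin{prop}\label{ChartProp}
Every $p \in U$ has density one. In a neighborhood of $p$, the map $F$ is single-valued, Lipschitz, and a homeomorphism onto an open set $\Omega \subset \R^n$, and
\begin{equation}\label{Bounds}
W,\,V \geq c_0I \text{ for some } c_0 > 0, \qquad \int_{\Omega}\left(\rho^{n+1} + \rho\,|A|^2\right)dy\,dz < \infty.
\end{equation}
\end{prop}

\noindent We begin with balls that are nearly Euclidean. Say that $B = B_r(x) \subset U$ is $\delta$-Euclidean if all balls with center in $B$ and radius at most $r$ have volume ratio at least $1-\delta$. Fix $q > 1$ with $\dim\Sigma < n-q$, so close to one that its conjugate exponent $q'$ exceeds $n^2$.

\begin{lem}\label{AlmostFlat}
There are constants $\delta_0,\,c > 0$ and $C$ depending on $n$ and $q$ such that, if $B_r(x)$ is $\delta$-Euclidean with $\delta \leq \delta_0$, then in $B_{cr}(x)$ the following hold. We have $|G| + |G^{-1}| \in L^{q'}$, the forms $dF_a$ are the differentials of harmonic functions, and after normalizing at a suitable point $F$ is $C\delta^{1/2}$-splitting.
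\end{lem}
\begin{proof}
Let $B'$ be a ball of radius $t$ such that $5B' \subset B_r(x)$, and let $x_1 \in B' \cap M$. By (R3) we can write $dm = s^{n-1}j(s,e)\,ds\,de$ in polar coordinates centered at $x_1$, where we set $j = 0$ once the geodesic $\gamma_e$ has left $M$ or ceased to minimize. While $j > 0$, the Riccati equation gives
$$\partial_s\log j \leq -s^{-2}\int_0^s \tau^2\Ric(\gamma_e',\gamma_e')\,d\tau.$$
Thus $j$ decreases from one, and the volume bound for $B_{4t}(x_1)$ implies that $\int(1-j(2t,e))\,de \leq C\delta$. By (\ref{Speed}) and Cauchy-Schwarz, for $s \leq 2t$ we have
$$\dist^2\big(G(\gamma_e(s/2)),\,G(\gamma_e(s))\big) \leq \frac{C}{s}\int_0^s\tau^2\Ric(\gamma_e',\gamma_e')\,d\tau \leq -Ct\,\partial_s\log j.$$
Multiplying by $s^{n-1}j$ and integrating, we see that the average over $x_2 \in B'$ of $\dist^2(G(\bar{x}),G(x_2))$ is at most $C\delta$, where $\bar{x}$ is the (almost everywhere unique) midpoint of $x_1$ and $x_2$. Exchanging the roles of the two points gives
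$$\avg_{B' \times B'}\,\dist^2(G(x_1),G(x_2)) \leq C\delta.$$
We can therefore normalize so that $\dist(G,I)$ has average and BMO norm at most $C\delta^{1/2}$ in $B_{cr}(x)$. For $\delta_0$ small, and after decreasing $c$, the John-Nirenberg inequality gives $|G| + |G^{-1}| \in L^{q'}$ and $\avg|G-I| \leq C\delta^{1/2}$.

We now show that $\omega = dF_a$ has no periods. By (R4) there is a harmonic homeomorphism $\Phi$ from an open set $U' \supset B_{cr}(x)$ onto a Euclidean ball, where we decrease $c$ so that $\omega \in L^{q'}(U')$. This map is locally Lipschitz, and it is smooth on $M$. Given a loop $\gamma$ in $U' \backslash \Sigma$, choose a closed $(n-1)$-form with compact support in $\Phi(U' \backslash \Sigma)$ that is Poincar\'{e} dual to $\Phi(\gamma)$ in that open set. It equals $d\sigma$ for some $\sigma$ with compact support in the ball. Since $\Phi$ is a homeomorphism, $d(\Phi^*\sigma)$ is dual to $\pm\gamma$. Using the cutoffs (\ref{Cutoff}) we conclude that
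$$\left|\int_{\gamma}\omega\right| = \lim_j\left|\int \eta_j\,\omega \wedge d(\Phi^*\sigma)\right| = \lim_j\left|\int d\eta_j \wedge \omega \wedge \Phi^*\sigma\right| = 0.$$
Hence $F_a$ is single-valued and belongs to $W^{1,2}_{loc}(U')$. It is harmonic on $M$ and its gradient is in $L^{q'}$, so the same cutoffs show that it is harmonic in $U'$.
\end{proof}

Let $S \subset U$ be the relatively closed set of points with density at most $1-\delta_0$. By (R1), Lemma \ref{AlmostFlat} applies near each point of $U \backslash S$.

\begin{lem}\label{CodimThree}
The set $S$ has dimension at most $n-3$, and is empty if $n = 2$.
\end{lem}
\begin{proof}
Suppose that rescalings of $X$ at a point of $U$ converge to a cone as in (R5). It suffices to show that the cone angle is $2\pi$. Cover a loop around the spine by a finite chain of very small balls. The cone is flat near this loop, so by volume convergence Lemma \ref{AlmostFlat} applies to the approximating balls with $\delta \to 0$. On each of them $G$ is asymptotically constant, and the constants agree asymptotically on overlaps. Hence a single normalization makes $F$ an $o(1)$-splitting map on all of them. By (R4), the local branches of $F$ subconverge, after subtracting constants, to isometric charts along the loop. These differ by translations on overlaps. The holonomy of the flat metric along the loop, which is the rotation by the cone angle, is therefore trivial.
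\end{proof}

\begin{lem}\label{WeakSuper}
For all Lipschitz functions $\varphi \geq 0$ with compact support in $U$ we have
$$\int\varphi^2|A|^2\,dm \leq C(n)\int|\nabla\varphi|^2\,dm, \qquad \int\varphi\,|A|^2\,dm \leq C(n)\int\nabla H \cdot \nabla\varphi\,dm.$$
\end{lem}
\begin{proof}
Assume first that $\varphi$ is supported in $U \backslash S$. There the $F_a$ are locally harmonic functions, so by (R2) the functions $\xi \cdot G_I\xi$ are locally bounded, in $W^{1,2}_{loc}$, and subharmonic. Let $\psi = \varphi\,\chi(h_I)$, where $0 \leq \chi \leq 1$ is Lipschitz, nonincreasing, and vanishes for large arguments. Write $G_I^{-1} = \int\xi \otimes \xi\;\mathcal{N}(\xi)\,d\xi$, where $\mathcal{N}$ is the Gaussian density with covariance $G_I^{-1}$. Apply (\ref{ACPart}) to $\xi \cdot G_I\xi$ with the test function $\psi\,\mathcal{N}(\xi)$, and integrate in $\xi$. We get
$$-\int\nabla G_I : \nabla(\psi\,G_I^{-1})\,dm \geq \int_M\psi\,G_I^{-1} : \Delta G_I\,dm,$$
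which by the chain rule says that $\int\nabla h_I \cdot \nabla\psi \geq \int\psi\,Q_I$. Since $\chi' \leq 0$, it follows that
$$\int\chi(h_I)\,\nabla h_I \cdot \nabla\varphi\,dm \geq \int\chi(h_I)\,\varphi\,Q_I\,dm.$$
Replacing $\varphi$ by $\varphi^2$ and using $|\nabla h_I|^2 \leq nQ_I$ gives $\int\chi(h_I)\varphi^2Q_I \leq C\int|\nabla\varphi|^2$. We may thus let $\chi$ increase to one in both inequalities. Summing over $I$ and using (\ref{HIneq}) proves the lemma in this case. In general we replace $\varphi$ by $\varphi\eta_j$, where $\eta_j$ are the cutoffs (\ref{Cutoff}) for $S \cap \mathrm{supp}\,\varphi$ with exponent $2$, which exist by Lemma \ref{CodimThree}. We pass to the limit in the first inequality, and then in the second.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{ChartProp}}]
Rescale so that $B_r(p)$ becomes $B_1$. Below, $o(1)$ refers to $r \to 0$, and constants are independent of $r$. Let $f_0 = d(p,\cdot)^2/2$. Following \cite{CC}, solve $\Delta f = n$ in $B_1$ with $f_0 - f \in W^{1,2}_0(B_1)$. By (R2) the measure $n - \Delta f_0$ is nonnegative. Testing it with $\min\{1,(2-d(p,\cdot))_+\}$ and using (R1), we see that its mass in $B_1$ is at most $2(2^nm(B_1) - m(B_2)) = o(1)$. Since $0 \leq f_0 - f \leq C$, we have
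\begin{equation}\label{fClose}
\|f - f_0\|_{W^{1,2}(B_1)} = o(1).
\end{equation}
The function $\frac{1}{2}|\nabla f|^2 - f$ is thus $o(1)$ in $L^1$. It is subharmonic by (R2), so (\ref{ACPart}) with a cutoff of bounded Laplacian and the Bochner formula on $M$ give
\begin{equation}\label{fHess}
\int_{B_{1/2}}\left(|\nabla^2f - g|^2 + \Ric(\nabla f,\nabla f)\right)dm = o(1).
\end{equation}
The first inequality in Lemma \ref{WeakSuper} bounds $\nabla H$ in $L^2(B_{1/2})$. The second, with $\varphi = (1/8 - f_0)_+$, gives
$$c\int_{B_{1/4}}|A|^2\,dm \leq \int_{B_{1/2}}\left(|\nabla H \cdot \nabla f| + |\nabla H|\,|\nabla(f-f_0)|\right)dm = o(1),$$
where we used (\ref{HIneq}), (\ref{fClose}) and (\ref{fHess}).

Let $e_1,\dots,e_n$ be the orthonormal frame on $U \backslash \Sigma$ obtained from the $\nabla F_a$ by the Gram-Schmidt process. It satisfies $|\nabla e_a| \leq C|A|$. The bounded functions $\zeta_a := \nabla f \cdot e_a$ therefore satisfy $\nabla\zeta_a - e_a = o(1)$ in $L^2(B_{1/4})$. Let $\Phi_a$ be the harmonic replacement of $\zeta_a$ in $B_{1/8}$, and let $v_a = \zeta_a - \Phi_a$. Integrating by parts with the help of (\ref{Cutoff}), we have
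$$\int_{B_{1/8}}|\nabla v_a|^2\,dm = \int_{B_{1/8}}\big((\nabla\zeta_a - e_a) \cdot \nabla v_a - v_a\dv e_a\big)\,dm.$$
Hence $\nabla v_a = o(1)$ in $L^2$, and $\Phi$ is $o(1)$-splitting. By (R4), $p$ has density one.

For any $\delta > 0$, small balls centered at $p$ are thus $\delta$-Euclidean. By Lemma \ref{AlmostFlat} and (R4), $F$ is a harmonic homeomorphism near $p$. The gradient estimate bounds $G$, which gives the lower bounds on $W$ and $V$. The integral bounds follow from Lemmas \ref{AlmostFlat} and \ref{WeakSuper}, since $\rho^2 = \det G^{-1}$.
\end{proof}

\section{Positivity of the Monodromy}\label{Pos}

From now on we work in the coordinates $(y,z)$, and we write $\Sigma$ for its image under the Lipschitz map $F$. We will only use the following information:
\begin{itemize}
\item[($*$)] The set $\Sigma \subset \Omega$ is relatively closed with $\mathcal{H}^{n-1}(\Sigma) = 0$. On $\Omega \backslash \Sigma$ the matrices $W$, $V$ and $\theta \bmod \Z$ are single-valued, and are given locally by smooth solutions $K$ to (\ref{SMA}). The bounds (\ref{Bounds}) hold.
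\end{itemize}
In Euclidean norms we then have $|W| + |V| \leq C\rho$ and $|D^3K| \leq C\rho^{3/2}|A| \in L^1_{loc}$. Almost every line in a given direction misses $\Sigma$, so $W,\,V \in W^{1,1}_{loc}(\Omega)$. We define the distributions
$$T_{ij\alpha\beta} := -\partial_{\alpha\beta}W_{ij} - \partial_{ij}V_{\alpha\beta}, \qquad T(\xi,\eta) := \sum T_{ij\alpha\beta}\,\xi_i\xi_j\eta_{\alpha}\eta_{\beta},$$
which vanish away from $\Sigma$. The main result of this section is:

\begin{prop}\label{Positivity}
Assume $(*)$. Then $T(\xi,\eta) \geq 0$ for all $\xi \in \R^k$ and $\eta \in \R^l$.
\end{prop}

\noindent We will write $T(\xi,\eta)$ as a limit of divergences of vector fields that vanish where $\rho$ is large. Integrality implies that these fields have no flux through $\Sigma$, and a calculation shows that their divergences are nonnegative.

\subsection{Integration by Parts}
Let $\mathcal{T}$ be the class of bounded functions with compact support in $\Omega$ that are locally Lipschitz on $\Omega \backslash \Sigma$, have square integrable gradient, and vanish where $\rho$ is sufficiently large. Where $\rho$ is bounded, $g$ is comparable to the Euclidean metric. Hence $\mathcal{T} \subset W^{1,2}(\R^n)$, and by (\ref{Bounds}) the class $\mathcal{T}$ is closed under multiplication by locally Lipschitz functions of $(W,V)$. We call a vector field \emph{admissible} if it is a finite sum of fields
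$$\psi\,\rho^{-1}\left(K_{bcd}\,\partial_a - K_{acd}\,\partial_b\right), \quad \psi \in \mathcal{T}.$$
Since $g^{ab}K_{abd} = 0$, we have $\nabla K_{cd} = g^{ab}(K_{cbd}\,\partial_a - K_{abd}\,\partial_c)$. Thus $\psi\nabla f$ is admissible whenever $\psi \in \mathcal{T}$ and $f$ is a smooth function of $(W,V)$.

The next lemma is a version of the familiar fact that circle-valued maps with finite energy have no vortices.

\begin{lem}\label{NoFlux}
If $\Xi$ is admissible, then $\int_{\Omega \backslash \Sigma}\dv\Xi\,dm = 0$.
\end{lem}
\begin{proof}
We need to show that $\int(\psi_aK_{bcd} - \psi_bK_{acd})\,dy\,dz = 0$. Take $\zeta \in \mathcal{T}$ equal to one near the closure of $\{\psi \neq 0\}$ in $\Omega \backslash \Sigma$, for example the product of a function of $\rho$ with a smooth cutoff. Then $v := \zeta e^{2\pi\sqrt{-1}K_{cd}}$ and $\psi\bar{v}$ are compactly supported functions in $W^{1,2}(\R^n)$, so
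$$0 = \int\big((\psi\bar{v})_av_b - (\psi\bar{v})_bv_a\big)\,dy\,dz = 2\pi\sqrt{-1}\int(\psi_aK_{bcd} - \psi_bK_{acd})\,dy\,dz. \qedhere$$
\end{proof}

\subsection{A Divergence Inequality}
Let $I = \{2,\dots,k\}$ and $J = \{k+1,\dots,n-1\}$, so that $h_I = \log(\rho/W_{11})$ and $h_J = \log(\rho/V_{nn})$. Let
$$\hat{W} := W^{-1} - \frac{e_1 \otimes e_1}{W_{11}}, \qquad \hat{V} := V^{-1} - \frac{e_n \otimes e_n}{V_{nn}}, \qquad \Psi := \frac{W_{11}V_{nn}}{\rho},$$
where $e_a$ now denotes the standard basis, and define the vector fields
$$Z := \rho^{-1}(K_{1nn}\,\partial_1 - K_{11n}\,\partial_n), \qquad Y := \sum\hat{W}^{ij}\hat{V}^{\alpha\beta}(K_{i\alpha\beta}\,\partial_j - K_{ij\alpha}\,\partial_{\beta}).$$
The field $Z$ is divergence-free on $\Omega \backslash \Sigma$. The field $Y$ is a correction which vanishes if $k = 1$ or $l = 1$, and in particular if $n \leq 3$.

\begin{lem}\label{Key}
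There exists $\epsilon(n) > 0$ such that the following holds for all $t \in \R$. If
$$\Lambda := h_I + h_J + \epsilon\log\rho \quad \text{and} \quad s := (t-\Lambda)_+,$$
then the vector field
$$\Xi_t := s^4Z - 4s^3\Psi\,\nabla\Lambda - \min\{4s^3,\,s^4\}\,\Psi\,Y$$
satisfies $\dv\Xi_t \geq 0$ almost everywhere in $\Omega \backslash \Sigma$.
\end{lem}
\begin{proof}
Let $B := (Z + \nabla\Psi)/\Psi$ and $S := \nabla\Lambda$. Using that $\dv Z = 0$ and $Z \cdot Y = 0$, we find in $\{s > 0\}$ that
\begin{equation}\label{Div}
\mathcal{D} := \frac{\dv\Xi_t}{4s^3\Psi} = -\Delta\Lambda - \tau\dv Y - B \cdot (S + \tau Y) + \gamma\,Y \cdot S + \lambda|S|^2.
\end{equation}
Here $\lambda = 3/s$, and $(\tau,\gamma)$ equals $(1,\,3/s)$ if $s > 4$ and $(s/4,\,1)$ if $s \leq 4$.

\vspace{1mm}

{\bf Step 1: The Terms.} Normalize at a point, preserving the directions of $\partial_1$ and $\partial_n$. This multiplies $Z$ and $\Psi$ by the same positive constant, adds a constant to $\Lambda$, and leaves $Y$ unchanged. Let $P = \nabla h_I$, $R = \nabla h_J$ and $L = \nabla\log\rho$, so that $S = P + R + \epsilon L$. By (\ref{Diff}) and Lemma \ref{Super},
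$$A_{11a} + A_{nna} + P_a - R_a = 0, \qquad \partial_a\log\Psi = A_{11a} - R_a = -A_{nna} - P_a.$$
It follows that
$$B_1 = -P_1, \qquad B_n = -R_n, \qquad Y_1 = Y_n = 0.$$
For $a \in I$ we have $Y_a = -R_a$, and we set $(p_a,q_a) = (A_{11a},\,A_{nna})$. For $a \in J$ we have $Y_a = -P_a$, and we set $(p_a,q_a) = (-A_{nna},\,-A_{11a})$. In both cases
\begin{equation}\label{Middle}
B_a = \tfrac{1}{2}(p_a - q_a - S_a + \epsilon L_a), \qquad Y_a = -\tfrac{1}{2}(p_a + q_a + S_a - \epsilon L_a).
\end{equation}
The fourth derivatives of $K$ cancel in $\dv Y$. Since cofactor matrices are divergence-free, we have $\sum_j\partial_j(\rho\hat{W}^{ij}) = -\delta_{i1}P_1$ and $\sum_{\beta}\partial_{\beta}(\rho\hat{V}^{\alpha\beta}) = -\delta_{\alpha n}R_n$. Thus
\begin{align*}
\dv Y &= P_1R_1 + P_nR_n + \sum_{i \in I}\sum_{(\alpha,\beta) \neq (n,n)}A_{i\alpha\beta}^2 + \sum_{\alpha \in J}\sum_{(i,j) \neq (1,1)}A_{ij\alpha}^2 \\
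&\leq P_1R_1 + P_nR_n + 2\sum_{a \in I,\;b \in J,\;c}A_{abc}^2.
\end{align*}
The last term is part of $Q_I + Q_J$. The rest of $Q_I + Q_J$ is the sum of $A_{abc}^2$ over $1 < a < n$, $b \in \{1,n\}$ and all $c$. Keeping the terms with $c = a$ or $c = b$, and applying Lemma \ref{Super} to $\log\rho$, we obtain
\begin{equation}\label{Second}
-\Delta\Lambda - \tau\dv Y \geq \frac{\epsilon}{n}|L|^2 + \sum_{a \in \{1,n\}}\left(\frac{P_a^2 + R_a^2}{n} - \tau P_aR_a\right) + \sum_{1 < a < n}(p_a^2 + q_a^2).
\end{equation}
We substitute this into (\ref{Div}), set aside the term $\epsilon|L|^2/n$, and consider each direction $a$ separately.

\vspace{1mm}

{\bf Step 2: The Directions $1$ and $n$.} Since $R_1 = S_1 - P_1 - \epsilon L_1$, the contribution of $a = 1$ is
$$\frac{P_1^2 + R_1^2}{n} + \left[\tau P_1^2 + (1-\tau)P_1S_1 + \lambda S_1^2\right] + \epsilon\tau P_1L_1.$$
The bracket is nonnegative, because either $\tau = 1$ or $4\tau\lambda = 3$. The contribution is therefore at least $-C\epsilon^2L_1^2$. The case $a = n$ is the same, with $P$ and $R$ exchanged.

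\vspace{1mm}

{\bf Step 3: The Remaining Directions.} Fix $1 < a < n$ and drop the index. By (\ref{Middle}), the contribution is
$$\mathcal{Q} := p^2 + q^2 + \frac{1}{2}S(S - p + q) + \frac{\tau}{4}\left(p^2 - (S+q)^2\right) - \frac{\gamma}{2}S(S + p + q) + \lambda S^2,$$
up to an error of size $C\epsilon|L|(|p| + |q| + |S| + \epsilon|L|)$, with $C$ independent of $\lambda$. The form $\mathcal{Q}$ is affine in $(\tau,\gamma,\lambda)$ and increasing in $\lambda$. After decreasing $\lambda$ to $3\gamma/4$, the parameters lie in the triangle with vertices $(1,0,0)$, $(1,1,\frac{3}{4})$ and $(0,1,\frac{3}{4})$. At these vertices $\mathcal{Q}$ equals
\begin{gather*}
\tfrac{5}{4}p^2 + \tfrac{3}{4}q^2 + \tfrac{1}{4}S^2 - \tfrac{1}{2}Sp, \qquad \tfrac{5}{4}p^2 + \tfrac{3}{4}q^2 + \tfrac{1}{2}S^2 - Sp - \tfrac{1}{2}Sq, \\
\text{and} \quad p^2 + q^2 + \tfrac{3}{4}S^2 - Sp.
\end{gather*}
All three are positive definite. Hence $\mathcal{Q} \geq c(p^2 + q^2 + S^2)$, and the contribution is again at least $-C\epsilon^2L_a^2$.

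We conclude that $\mathcal{D} \geq (\epsilon/n - C(n)\epsilon^2)|L|^2$, which is nonnegative for $\epsilon$ small.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{Positivity}}]
By homogeneity and continuity we may assume that $\xi$ and $\eta$ are primitive integer vectors. After unimodular integer changes of variable in $y$ and in $z$, which preserve $(*)$, we may assume that $\xi = e_1$ and $\eta = e_n$. Let $0 \leq \varphi \in C^{\infty}_0(\Omega)$. Then
$$\langle T(e_1,e_n),\varphi\rangle = \int(K_{11n}\varphi_n - K_{1nn}\varphi_1)\,dy\,dz = -\int Z \cdot \nabla\varphi\,dm.$$
By (\ref{Bounds}) we have $\Lambda \geq \epsilon\log\rho - C$. Thus $\Xi_t$ vanishes where $\rho$ is large, and $\varphi\,\Xi_t$ is admissible. Lemmas \ref{NoFlux} and \ref{Key} give
$$-\int t^{-4}\,\Xi_t \cdot \nabla\varphi\,dm \geq 0.$$
As $t \to \infty$ the fields $t^{-4}\Xi_t$ converge pointwise to $Z$. They are bounded by $C\Psi|A| \leq C\rho|A|$, which is locally integrable with respect to $m$ by (\ref{Bounds}). Since $|\nabla\varphi|$ is bounded, the result follows by dominated convergence.
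\end{proof}

\section{Proof of Theorem \ref{Main}}\label{ProofMain}

In this section we continue to assume $(*)$, with $0 \in \Omega$. The matrix-valued form $\sigma := d\theta$ is smooth on $\Omega \backslash \Sigma$ and locally integrable on $\Omega$. Since $W,\,V \in W^{1,1}_{loc}$, in the sense of distributions we have
\begin{equation}\label{Curl}
\sigma_{i\alpha} = \sum_j\partial_{\alpha}W_{ij}\,dy_j - \sum_{\beta}\partial_iV_{\alpha\beta}\,dz_{\beta}, \qquad d\sigma_{i\alpha} = \sum_{j,\beta}T_{ij\alpha\beta}\,dy_j \wedge dz_{\beta}.
\end{equation}
Let $N(y,y';z,z')$ be the integral of $\sigma$ along the boundary of the rectangle with successive vertices $(y,z)$, $(y',z)$, $(y',z')$, $(y,z')$. It is defined on the open set of rectangles whose boundaries miss $\Sigma$, where it is a locally constant integer matrix. Let $N^{\delta}$ be the same integral for a mollification of $\sigma$ at scale $\delta$, and let $T^{\delta}$ be the mollification of $T$. For each rectangle as above, $N^{\delta} = N$ when $\delta$ is small. By (\ref{Curl}), $N^{\delta}$ is additive in the pair $(y,y')$ and in the pair $(z,z')$, and with $\xi = y'-y$ and $\eta = z'-z$ we have
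\begin{equation}\label{Flux}
\xi \cdot N^{\delta}\eta = \int_0^1\int_0^1T^{\delta}(\xi,\eta)(y + s\xi,\,z + t\eta)\,ds\,dt \geq 0.
\end{equation}
Almost every translate of a given rectangle has boundary disjoint from $\Sigma$, and $N^{\delta} \to N$ in $L^1_{loc}$ as a function of the translation. We thus obtain from (\ref{Flux}) the following criterion: if $\xi \cdot N\eta = 0$ for almost every translate of every small rectangle in an open set, then $T = 0$ in this set.

\begin{lem}\label{Planes}
There are finite unions $\mathcal{P}_1 \subset \R^k$ and $\mathcal{P}_2 \subset \R^l$ of rational hyperplanes through the origin such that, near the origin, $T$ is supported in $\mathcal{P}_1 \times \mathcal{P}_2$.
\end{lem}
\begin{proof}
We work in a small product of balls. Let $D_1$ and $D_2$ be translates of $\mathbb{Q}^k$ and $\mathbb{Q}^l$. For almost every choice of translations, all rectangles with vertices in $D_1 \times D_2$ have boundary disjoint from $\Sigma$. Fix $z_0 \in D_2$, and fix a simplex $\mathcal{S} \subset \R^k$ with vertices $y_0,\dots,y_k \in D_1$ that contains the origin in its interior.

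For each $i$, consider the map
$$z \in D_2 \mapsto N(y_0,y_i;z_0,z)^T(y_i - y_0) \in \R^l.$$
It is monotone by additivity and (\ref{Flux}), hence locally bounded. Since $y_i - y_0$ is rational, it takes values in a lattice. It therefore takes finitely many values in a smaller ball $B$. By monotonicity, the sets where it takes two distinct values $v$ and $v'$ lie in opposite closed half-spaces with normal $v - v'$. Let $\mathcal{P}_2$ be the union of the finitely many hyperplanes obtained in this way, and let $\mathcal{C}$ be a component of $B \backslash \mathcal{P}_2$. All $k$ maps are constant on $\mathcal{C} \cap D_2$.

Fix $z,\,z' \in \mathcal{C} \cap D_2$ and let $\eta = z' - z$. By (\ref{Curl}), the Jacobian matrix of the map $y \mapsto N^{\delta}(y_0,y;z,z')\eta$ is
$$\int_0^1\sum_{\alpha,\beta}T^{\delta}_{ij\alpha\beta}(y,\,z + t\eta)\,\eta_{\alpha}\eta_{\beta}\,dt,$$
which is symmetric and nonnegative. This map is thus the gradient of a convex function $f \geq 0$ with $f(y_0) = 0$. For $\delta$ small, the previous paragraph shows that $Df(y_i) \cdot (y_i - y_0) = 0$. Convexity gives $f(y_i) = 0$ for all $i$, and hence $f = 0$ on $\mathcal{S}$.

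It follows that $\xi \cdot N\eta = 0$ for every rectangle in $\mathrm{int}\,\mathcal{S} \times \mathcal{C}$ with vertices in $D_1 \times D_2$. By density the same holds for all rectangles in this set whose boundaries miss $\Sigma$, so $T = 0$ there. Thus $T$ is supported in $\R^k \times \mathcal{P}_2$ near the origin. To conclude, we exchange the roles of $y$ and $z$, and discard the hyperplanes that miss the origin.
\end{proof}

\begin{lem}\label{Removable}
The affine structure and the metric extend smoothly to $\Omega \backslash \mathrm{supp}\,T$.
\end{lem}
\begin{proof}
In a product of balls where $T = 0$, the form $\sigma$ is closed, so $\theta$ has a real-valued lift in $W^{1,1}_{loc}$. The matrix with blocks $W$, $\theta$, $\theta^T$ and $-V$ has totally symmetric derivative, so it is the Hessian of a single function $K$. The Euclidean Laplacian of $K$ is $\mathrm{tr}\,W - \mathrm{tr}\,V \in L^{n+1}$. Hence $K \in W^{2,\,n+1}_{loc} \subset C^1$.

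Since $K$ is uniformly convex in $y$ and uniformly concave in $z$, the maps
$$\Phi := (y,\,-K_z) \quad \text{and} \quad \Phi^* := (K_y,\,z)$$
are homeomorphisms onto open sets. They are in $W^{1,\,n+1}_{loc}$, so they map $\Sigma$ to null sets. After shrinking the balls, the function
$$u(y,x'') := \max_z\,(K(y,z) + x'' \cdot z)$$
is convex and satisfies $Du \circ \Phi = \Phi^*$. It is thus strictly convex in the image of $\Phi$. It solves (\ref{MA}) classically away from $\Phi(\Sigma)$, and this set and its gradient image are null, so $u$ is an Alexandrov solution. Strictly convex Alexandrov solutions to (\ref{MA}) are smooth (see \cite{F}). It follows that $K$ is smooth, and that $\Phi$ is the required affine chart.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
Proposition \ref{ChartProp} gives the statements about the tangent cone and the coordinates, and shows that $(*)$ holds. By Lemmas \ref{Planes} and \ref{Removable}, the structure is smooth in a small ball away from $\mathcal{P}_1 \times \mathcal{P}_2$.

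Let $E_1 \subset \mu^{\perp}$ and $E_2 \subset \nu^{\perp}$ be faces of codimension one of the two hyperplane arrangements, with $\mu$ and $\nu$ primitive. Let $N$ be the period of $\sigma$ along a small positively oriented loop around the relative interior of $E_1 \times E_2$. If $\mu \cdot \xi > 0$ and $\nu \cdot \eta > 0$, then this loop is homotopic to the boundary of a small rectangle with sides in the directions $\xi$ and $\eta$. By (\ref{Flux}) we have $\xi \cdot N\eta \geq 0$ for all such $\xi$ and $\eta$. This forces
$$N = w\,\mu \otimes \nu, \qquad w \geq 0,$$
and $w$ is an integer because the entries of $\mu \otimes \nu$ have no common factor. Since $x'' = -K_z$, the monodromy has the stated form.

Let $\Gamma'$ be the union of the closed cones $E_1 \times E_2$ with $w > 0$. Every neighborhood of a point of $\Gamma'$ contains loops with nontrivial monodromy, so $\Gamma' \subset \Gamma$. Away from $\Gamma'$, almost every translate of a small rectangle meets $\mathcal{P}_1 \times \mathcal{P}_2$ only in finitely many interior points of cones with $w = 0$, and so has $N = 0$. Hence $T = 0$ away from $\Gamma'$, and $\Gamma = \Gamma'$ by Lemma \ref{Removable}.

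Finally, consider a small two-sphere that links a face of dimension $n-3$. The loops around the adjacent cones bound a region of this sphere on which $\sigma$ is smooth and closed, so their periods sum to zero.
\end{proof}

\begin{rem}\label{Painleve}
Sections \ref{Pos} and \ref{ProofMain} show that the description of $\Gamma$ in Theorem \ref{Main} holds under the hypotheses $(*)$ alone, with no reference to $X$. When $n = 2$ this is a consequence of Painlev\'{e}'s theorem, since $V = W$ is harmonic and $e^{-2\pi V}$ is the modulus of a bounded holomorphic function on $\Omega \backslash \Sigma$. This case also shows that integrality is needed. If $V \geq 1$ is the logarithmic potential of a measure on a Cantor set of dimension zero, then all the other conditions in $(*)$ hold.
\end{rem}

\section{Y-Shaped Singularities}\label{YSing}

In three dimensions the balancing condition gives a list of the possible vertices.

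\begin{thm}\label{YShaped}
Let $(X,\Sigma)$ be a compact singular Monge-Amp\`{e}re manifold of dimension three whose monodromy is split at every point. Then $X$ is a topological manifold, and $\Gamma$ is the disjoint union of finitely many circles and a finite graph whose vertices have valence at least three. In the coordinates $(y,z)$ at a vertex, $\Gamma$ lies in a coordinate plane and consists of the outer normal rays to the sides of a convex lattice polygon. The weights are the lattice lengths of the sides.
\end{thm}

\begin{proof}[{\bf Proof of Theorem \ref{YShaped}}]
Theorem \ref{Main} provides a chart at every point. Let $p \in \Gamma$. We may assume that $(k,l) = (2,1)$, the other case being symmetric. Then $E_2 = \{0\}$, so near $p$ the set $\Gamma$ consists of finitely many rays in the plane $\{z = 0\}$. If $v_j$ are their primitive directions and $w_j > 0$ their weights, then the balancing condition reads
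$$\sum_j w_jv_j = 0.$$
There are thus at least two rays, and if there are exactly two then they form a line with constant weight. If there are three or more, then we rotate the vectors $w_jv_j$ by a right angle and place them end to end in cyclic order, which gives the polygon. Points of the latter type are isolated, and the conclusion follows by compactness.
\end{proof}

\begin{rem}
A vertex is Y-shaped exactly when its polygon is a triangle. The standard triangle gives the monodromy of the positive and negative vertices from \cite{Gr}. These correspond to the two choices of $(k,l)$, and are exchanged by the Legendre transform. We stress that the edges are straight in the mixed coordinates $(y,z)$. We make no such claim in the affine coordinates $x$.
\end{rem}

\end{document}
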